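\documentclass[10pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Leb}{Leb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[A regularity threshold for reflected rough equations]{A universal regularity threshold for reflected rough differential equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study differential equations driven by a fractional Brownian motion, with an elliptic noise coefficient, which are reflected along a $\gamma$-H\"older vector field at the boundary of a $C^{1,\gamma}$ domain. For $\gamma<1$ such equations can have several solutions even when the signal is smooth. We prove that if $\gamma>\frac12$ then, in any dimension, there is exactly one solution for almost every path of the noise. This holds for every Hurst index $H>\frac14$, and for every $H\in(0,1)$ if the noise is additive. Conversely, for every $H\in(0,1)$ and $\gamma<\frac12$ we construct a $\gamma$-H\"older reflection field on a half-space for which pathwise uniqueness fails. The critical regularity is therefore $\frac12$, whatever the Hurst index.
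\end{abstract}

\maketitle

\section{Introduction}

This paper is about uniqueness for the reflected equation
\begin{equation}\label{eq:main}
dY_t=b(Y_t)\,dt+f(Y_t)\,dB_t+v(Y_t)\,dL_t,\qquad Y_0=y_0,
\end{equation}
in a domain $D\subset\R^d$. One looks for continuous paths $Y$ and $L$ such that
\begin{equation}\label{eq:constraint}
Y_t\in\overline D,\qquad L_0=0,\qquad dL_t\ge0,\qquad 1_{\{Y_t\in D\}}\,dL_t=0 .
\end{equation}
The field $v$ points into $D$, the main example being the inner normal. The signal $B$ is a fractional Brownian motion (fBm) with Hurst index $H$.
\smallskip

For Brownian motion and regular data the theory is classical \cite{Tan79,LS84,Sai87}. Uniqueness rests on a one-sided bound on the reflection term, which for normal reflection is the exterior ball condition. Without it, for instance in a $C^{1,\gamma}$ domain with $\gamma<1$, even a linear signal may produce several solutions (Remark \ref{rem:peano}). Bass and Burdzy \cite{BB08} found that Brownian noise can repair this: normally reflected Brownian motion is pathwise unique in $C^{1,\gamma}$ domains if $\gamma>\frac12$. Their proof uses harmonic coordinates and It\^o's formula, and neither tool is available when $H\ne\frac12$.
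\smallskip

For other signals, difficulties appear already in smooth domains. Aida \cite{Aida15,Aida16} proved existence for rough paths of finite $p$-variation, $p<3$. Uniqueness has been established for additive signals in convex sets \cite{Tan79,CMR17}, for Young equations in an orthant \cite{FS15}, and for rough equations in dimension one \cite{DGHT19,ALP21}. Additive fractional noise with a singular drift and flat boundaries is treated in \cite{GM23}. On the other hand, Gassiat \cite{Gas21} exhibited a linear equation in a half-plane which, for $H<\frac12$, almost surely has infinitely many solutions. The noise coefficient in his example vanishes at the starting point, and he conjectured that non-degeneracy of the equation restores uniqueness.
\smallskip

There are thus two separate obstructions to uniqueness: the roughness of the signal, and the roughness of the boundary data. We show that elliptic fractional noise removes both at once, and we determine how much boundary roughness it can absorb. Consider the following statement, whose hypotheses are made precise in Section \ref{sec:results}.

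\begin{quote}
\textbf{Assertion (U)}$_{\gamma,H}$. In any dimension, for any $C^{1,\gamma}$ domain $D$, any $C^\gamma$ field $v$ pointing strictly inwards, any smooth $b$ and $f$ with $f$ elliptic (and constant if $H\le\frac14$), and any $y_0\in\overline D$, equation \eqref{eq:main} has exactly one solution for almost every path of $B$.
\end{quote}

\begin{theorem}\label{thm:intro}
For every $H\in(0,1)$, the assertion {\rm\textbf{(U)}$_{\gamma,H}$} is true if $\gamma>\frac12$ and false if $\gamma<\frac12$.
\end{theorem}

The positive part extends the theorem of Bass and Burdzy to all Hurst indices, to multiplicative noise and to oblique reflection. It gives uniqueness among all solutions, adapted or not. It also shows that for elliptic $f$ the conjecture of \cite{Gas21} holds well beyond smooth domains, in a range where the equation is ill-posed for smooth signals. The counterexample for $\gamma<\frac12$ has additive noise, a flat boundary and an oblique reflection field.
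\smallskip

It may be surprising that the threshold does not depend on $H$. For an irregular drift, the H\"older exponent required by Catellier and Gubinelli \cite{CG16} is $1-\frac1{2H}$, so that rougher noise regularizes more. Reflection, however, acts only at the times of contact with the boundary. Rougher noise makes these times rarer, and the two effects cancel exactly.
\smallskip

Section \ref{sec:results} contains the precise statements and some comments. They are proved in Section \ref{sec:proofs}, up to three Gaussian estimates which are established in Section \ref{sec:gauss}.

\section{Main results}\label{sec:results}

We work on the time interval $[0,1]$, with $d\ge2$, $\gamma\in(0,1)$ and an $m$-dimensional fBm $B$. Our assumptions are the following, for some $c_0>0$.
\begin{itemize}
\item[(A1)] $D=\{h>0\}$, where $h\in C^1(\R^d)$. The fields $\nabla h$ and $v$ are bounded and $\gamma$-H\"older on $\R^d$, and $\nabla h\cdot v\ge c_0$ on $\{|h|\le c_0\}$.
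\item[(A2)] $b:\R^d\to\R^d$ and $f:\R^d\to\R^{d\times m}$ are smooth and bounded with all their derivatives, and $ff^{\top}\ge c_0\,\mathrm{Id}$. If $H\le\frac14$, then $f$ is constant.
\end{itemize}
Assumption (A1) covers every bounded $C^{1,\gamma}$ domain, with normal reflection or with any $C^\gamma$ field pointing strictly inwards. For non-constant $f$ and $\frac14<H\le\frac12$ we use the geometric rough path lift of $B$ from \cite{CQ02}. Solutions, and adapted solutions, are defined in subsection \ref{sec:prel}.

\begin{theorem}\label{thm:pos}
Assume {\rm(A1)} with $\gamma>\frac12$ and {\rm(A2)}, and let $y_0\in\overline D$. Then the following hold almost surely.
\begin{enumerate}
\item Equation \eqref{eq:main} has exactly one solution $(Y,L)$. The process so defined is adapted to the completed filtration of $B$.
\item There is a finite random constant $C$ such that every solution $\widetilde Y$, started from any point $\widetilde y_0\in\overline D$, satisfies $\sup_t|\widetilde Y_t-Y_t|\le C|\widetilde y_0-y_0|$.
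\item Let $B^n$ be smooth paths converging to $B$ in the $\alpha$-H\"older rough path metric for some $\alpha\in(\frac14,H)$, or, if $f$ is constant, in some H\"older norm. Then any solutions $Y^n$ of \eqref{eq:main} driven by $B^n$ converge uniformly to $Y$.
\end{enumerate}
\end{theorem}

The exponent can be understood as follows. For every $H$, the solution meets the boundary in about $\eps^{-1}$ patches of diameter $\eps$, and receives a push of size $\eps$ in each. The oscillations of $v$ at wavelength $\eps$ then change the distance between two nearby solutions by a relative amount $\eps^\gamma$ per patch. To leading order the contact times are determined by the normal part of the noise, while the signs of these changes are determined by its tangential part, which is independent. The total relative change is thus of order $\eps^{\gamma-1/2}$. The second-order effects need not cancel, but they add up to at most $\eps^{2\gamma-1}$. Both quantities are summable over dyadic $\eps$ when $\gamma>\frac12$.

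When $\gamma<\frac12$, the same count suggests that small separations are strongly amplified. We turn this into a counterexample by letting the solution cross infinitely many amplifying regions as it leaves the origin.

\begin{theorem}\label{thm:neg}
Let $H\in(0,1)$, $\gamma<\frac12$ and $D=\R^3\times(0,\infty)$. There is a bounded $\gamma$-H\"older map $u:\R^3\to\R^3$ such that, with $v(y)=(u(y_1,y_2,y_3),1)$, the equation
\begin{equation}\label{eq:ce}
dY_t=dB_t+v(Y_t)\,dL_t,\qquad Y_0=0,
\end{equation}
has, on a suitable filtered probability space, two adapted solutions which are driven by the same $B$ and are almost surely different.
\end{theorem}

Theorem \ref{thm:intro} follows from these two results.

\begin{remark}\label{rem:peano}
The noise is essential in Theorem \ref{thm:pos}. Near the origin of $\R^2$, let $D$ lie above the graph of $\varphi(x)=-|x|^{1+\gamma}$, and take normal reflection and the additive signal $t\mapsto-te_2$. A particle sliding along the boundary obeys $\dot x=-\varphi'(x)/(1+\varphi'(x)^2)$, which has infinitely many solutions from $0$ whenever $\gamma<1$. In particular, the approximating equations in point (3) need not be well-posed. Ellipticity cannot simply be dropped either, by \cite{Gas21}.
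\end{remark}

\begin{remark}
Several ideas are borrowed from earlier work. Comparing an arbitrary solution with one along which the vector field averages well goes back to Davie \cite{Dav07} and to \cite{CG16}. It was combined with $p$-variation bounds for the Skorokhod map in \cite{GM23}, and our inequality \eqref{eq:sko} is a variant of the bound in \cite{FS15}. The freezing argument of subsection \ref{sec:avg} is in the spirit of stochastic sewing \cite{Le20} with shifted conditioning \cite{Ger23}. For reflected fBm on a half-line, the exponents of Proposition \ref{prop:contact} are those of \cite{Mol99,BCSW18}. The counterexample uses random alternating shears, as in \cite{Pie94}, in a cascade of the kind introduced by Tsirelson \cite{Tsi75}. For sharp non-uniqueness results for additive equations without reflection, see \cite{HR26}.
\end{remark}

\begin{remark}
We do not treat the endpoint $\gamma=\frac12$, and the null set in Theorem \ref{thm:pos} may depend on $y_0$. Theorem \ref{thm:neg} shows sharpness within the class {\rm(A1)}, in dimension $4$ and hence in all higher dimensions. It makes no claim about the subclass of normal reflections, for which sharpness in the Brownian case was conjectured in \cite{BB08}. Low dimensions may behave differently: in the plane, normally reflected Brownian motion is pathwise unique in all Lipschitz domains with constant one \cite{BB06}.
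\end{remark}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Preliminaries}\label{sec:prel}

\subsubsection{Notation}
For a path $x$ we write $x_{s,t}=x_t-x_s$. Its oscillation and its $p$-variation seminorm on an interval $J$ are $\osc(x;J)$ and $\|x\|_{p;J}$. The constants implicit in $\lesssim$ and $O(\cdot)$ may depend on the data, on auxiliary exponents and on the sample, but not on times or scales. Replacing $v$ by $v/\max(\nabla h\cdot v,c_0)$ only multiplies $dL$ by a positive continuous density. We therefore assume that
\[
\nabla h\cdot v=1\quad\text{on }\{|h|\le c_0\}.
\]

We use Young's inequality in the following form (cf.\ \cite[Chapter 6]{FV}). If $p<2$ and
$|\Xi_{s,t}-\Xi_{s,u}-\Xi_{u,t}|\le\|x\|_{p;[s,u]}\|y\|_{p;[u,t]}$ for all $s<u<t$, then every partition $(t_i)$ of $[s,t]$ satisfies
\begin{equation}\label{eq:young}
\Big|\sum_i\Xi_{t_i,t_{i+1}}-\Xi_{s,t}\Big|\le C_p\|x\|_{p;[s,t]}\|y\|_{p;[s,t]} .
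\end{equation}

\subsubsection{Definition of solutions}
Let $\Phi_t$ be the flow of the equation without reflection, $dy=b(y)dt+f(y)dB$, and put
\[
\xi_{s,t}(y)=f(y)B_{s,t}+b(y)(t-s).
\]
The maps $\Phi_t$ are smooth diffeomorphisms, adapted to $B$. Almost surely, for each $\alpha<H$ there is $K<\infty$ such that for all $z\in\R^d$ and $s\le t$,
\begin{equation}\label{eq:flow}
\begin{gathered}
|D\Phi_t(z)|+|D\Phi_t(z)^{-1}|+|D^2\Phi_t(z)|\le K,\\
|B_{s,t}|+|\Phi_t(z)-\Phi_s(z)|+|D\Phi_t(z)-D\Phi_s(z)|\le K|t-s|^\alpha,\\
|\Phi_t(z)-\Phi_s(z)-\xi_{s,t}(\Phi_s(z))|\le K|t-s|^{2\alpha}.
\end{gathered}
\end{equation}
Under the convergence in Theorem \ref{thm:pos} (3), the approximating flows satisfy \eqref{eq:flow} with common $\alpha$ and $K$, and converge locally uniformly with their first derivatives. These facts are elementary for constant $f$. In general they are standard results of rough path theory \cite[Chapters 10, 11 and 15]{FV}.

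A \emph{solution} of \eqref{eq:main} is a pair of continuous paths $(Y,L)$ satisfying \eqref{eq:constraint} and
\begin{equation}\label{eq:def}
Y_t=\Phi_t(Z_t),\qquad Z_t=y_0+\int_0^tD\Phi_s(Z_s)^{-1}v(Y_s)\,dL_s .
\end{equation}
This is equivalent to saying that $Y$ solves the rough differential equation driven by $B$ and by the bounded variation path $\int v(Y)dL$. Indeed, for a fixed additive path of bounded variation, the formula for $Z$ is the chain rule when $B$ is smooth, and it passes to rough path limits.

Given a solution, we write
\[
\cT=\{t:h(Y_t)=0\},\qquad Y^z_t=\Phi_t(Z_t+z),\qquad v^z_t=D\Phi_t(Z_t+z)D\Phi_t(Z_t)^{-1}v(Y_t).
\]
We call $\cT$ the contact set. Note that $Y^0=Y$ and $v^0=v(Y)$.

\begin{lemma}\label{lem:apriori}
Assume {\rm(A1)} and \eqref{eq:flow}. Then there is a solution from every starting point. Every solution satisfies
\begin{gather}
L_{s,t}+|Z_{s,t}|+|Y^z_{s,t}|\lesssim|t-s|^\alpha,\label{eq:holder}\\
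Y^z_t=Y^z_s+\xi_{s,t}(Y^z_s)+v^z_sL_{s,t}+O(|t-s|^{\alpha(1+\gamma)}),\label{eq:expY}
\end{gather}
and, if $h(Y_s)\le c_0$,
\begin{equation}\label{eq:exph}
h(Y_t)=h(Y_s)+\nabla h(Y_s)\cdot\xi_{s,t}(Y_s)+L_{s,t}+O(|t-s|^{\alpha(1+\gamma)}).
\end{equation}
The constants depend only on $\alpha$, $K$ and $h,v,b,f$.
\end{lemma}

\begin{proof}
Put $\rho=|t-s|^\alpha+L_{s,t}$. The paths $Z$ and $Y^z$ oscillate by $O(\rho)$ on $[s,t]$, so the bounded integrand in \eqref{eq:def} oscillates by $O(\rho^\gamma)$. Hence
\[
Z_{s,t}=D\Phi_s(Z_s)^{-1}v(Y_s)L_{s,t}+O(\rho^{1+\gamma}).
\]
Taylor's formula and \eqref{eq:flow} give \eqref{eq:expY} and \eqref{eq:exph} with remainder $O(\rho^{1+\gamma})$. Applying the second of these between the first and last contact times in $[s,t]$, we get
\begin{equation}\label{eq:boot}
L_{s,t}\lesssim|t-s|^\alpha+L_{s,t}^{1+\gamma}.
\end{equation}
Since $L$ is continuous, this implies $L_{s,t}\lesssim|t-s|^\alpha$ on short intervals, and hence on all intervals. The three estimates follow.

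For existence, let $Y^n$ follow the flow inside $D$. Each time it reaches a point $y\in\partial D$, let it jump by $v(y)/n$, and let $L^n$ jump by $1/n$. For large $n$ we have $h(y+v(y)/n)\ge1/(2n)$, so the jumps do not accumulate. The path $Z^n_t=\Phi_t^{-1}(Y^n_t)$ is piecewise constant, with jumps $D\Phi_t(Z^n_{t-})^{-1}v(y)/n+O(n^{-2})$. The computation above therefore gives \eqref{eq:boot} for $L^n$, with an additional term $1/n$. As $L^n$ moves by steps of size $1/n$, we obtain $L^n_{s,t}\lesssim|t-s|^\alpha+1/n$ for large $n$. A subsequence of $(Y^n,L^n)$ converges uniformly, and its limit satisfies \eqref{eq:constraint} and \eqref{eq:def}.
\end{proof}

\subsubsection{Adapted solutions}\label{sec:adapted}
Represent $B$ in terms of a two-sided Brownian motion $W$ as
\[
B_t=c_H\int_{-\infty}^t\big((t-u)^{H-1/2}-(-u)_+^{H-1/2}\big)\,dW_u .
\]
A random solution is called \emph{adapted} if it is adapted to a filtration $(\cF_t)$ such that $(W_u)_{u\le t}$ is $\cF_t$-measurable and the increments of $W$ after $t$ are independent of $\cF_t$. For $t\ge s$ we then have
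\begin{equation}\label{eq:lnd}
B_t=\E[B_t\,|\,\cF_s]+\widetilde B^s_t .
\end{equation}
Here the process $\widetilde B^s$ is independent of $\cF_s$, and its coordinates are i.i.d.\ centered Gaussian processes of variance $c_H'(t-s)^{2H}$.

An adapted solution exists on some probability space. Indeed, the approximations $(Y^n,L^n)$ above are adapted to $B$. By the bound on $L^n$, the laws of $(W,B,\Phi,Y^n,L^n)$ are tight, with continuous limits. Any limit is a solution, and the independence of $(W,Y^n,L^n)$ up to time $t$ from the later increments of $W$ passes to the limit.

We need two properties of adapted solutions, both proved in Section \ref{sec:gauss}. The first says that the contact set has dimension at most $H$.

\begin{proposition}\label{prop:contact}
Assume {\rm(A1)} and {\rm(A2)}, and let $(Y,L)$ be an adapted solution. Almost surely, for all $\eta>0$ and $a>H$:
\begin{enumerate}
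\item $\Leb\{t:h(Y_t)\le r\}\lesssim r^{1/H-1-\eta}$ for $0<r\le1$;
\item any family of non-overlapping intervals which meet $\cT$ and have lengths in $[\tau,2\tau]$ has $O(\tau^{-H-\eta})$ members;
\item any family of non-overlapping intervals which meet $\cT$ and have lengths at most $\tau$ satisfies $\sum|I|^a\lesssim\tau^{(a-H)/2}$.
\end{enumerate}
\end{proposition}

The second says that integration against $dL$ turns a suitable extension of $v|_{\partial D}$ into a $C^1$ field. Let $\mathbb B$ be the closed unit ball of $\R^d$.

\begin{proposition}\label{prop:avg}
Assume in addition that $\gamma>\frac12$, and let $\frac1\gamma<p<2$ and $y_*\in\partial D$. There are a function $\chi\in C_c^\infty(\R^d)$, equal to $1$ near $y_*$, and a bounded $\gamma$-H\"older field $\bar v$, equal to $v$ on $\partial D\cap\operatorname{supp}\chi$, such that almost surely
\[
G_t(z)=\int_0^t\chi(Y_u)\chi(Y^z_u)\,D\Phi_u(Z_u+z)^{-1}\bar v(Y^z_u)\,dL_u
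\]
defines a continuous path of finite $p$-variation with values in $C^1(\mathbb B;\R^d)$.
\end{proposition}

\subsection{Proof of Theorem \ref{thm:pos}}

Fix $p\in(\frac1\gamma,2)$, and $\alpha<H$ such that $\alpha\gamma p>H$. Let $(Y,L)$ be an adapted solution. Choose countably many pairs $(\chi,\bar v)$ from Proposition \ref{prop:avg} such that the interiors of the sets $\{\chi=1\}$ cover $\partial D$. Fix a sample for which \eqref{eq:flow} and both propositions hold, for all these pairs. The argument is now deterministic.

Let $(\widetilde Y,\widetilde L)$ be any solution for the same flow, from any starting point, and put $\delta=\widetilde Z-Z$. By \eqref{eq:flow}, $|\delta_t|$ is comparable to $|\widetilde Y_t-Y_t|$. We will prove the following.
\smallskip

\noindent\textbf{Claim.} \emph{Every $t_*\in[0,1]$ has a neighborhood $J=[t_0,t_1]$ in $[0,1]$ for which there are $c,C>0$, independent of $\widetilde Y$, such that $|\delta_{t_0}|\le c$ implies $\sup_J|\delta|\le C|\delta_{t_0}|$.}
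\smallskip

Below, $o(1)$ denotes a quantity tending to $0$ with $|J|+|\delta_{t_0}|$, uniformly in $\widetilde Y$, and all norms are taken on $J$. By \eqref{eq:holder}, both solutions stay within $o(1)$ of $Y_{t_*}$ on $J$. If $Y_{t_*}\in D$, then $\delta$ is constant on $J$ and the claim is clear. Otherwise, choose a pair $(\chi,\bar v)$ with $\chi=1$ near $Y_{t_*}$. On $J$ we may replace $v$ by $\bar v$ in both equations. Set
\[
V_t(z)=D\Phi_t(z)^{-1}\bar v(\Phi_t(z)),\qquad V_*=V_{t_*}(Z_{t_*}),\qquad\lambda_t=\widetilde L_{t_0,t}-L_{t_0,t}.
\]
Then
\begin{equation}\label{eq:delta}
\delta_t=\delta_{t_0}+V_*\lambda_t+R_t+S_t,
\end{equation}
where
\[
R_t=\int_{t_0}^t\big(V_u(Z_u+\delta_u)-V_u(Z_u)\big)dL_u,\qquad S_t=\int_{t_0}^t\big(V_u(\widetilde Z_u)-V_*\big)d\lambda_u .
\]
All the terms of \eqref{eq:delta} have bounded variation, hence finite $p$-variation.

The integrand of $S$ may have infinite $p$-variation, so we introduce a weaker seminorm. Let $\cT_J=(\cT\cap J)\cup\{t_0\}$ and
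\[
[x]_p=\sup\Big(\sum_I\osc(x;I)^p\Big)^{1/p},
\]
where the supremum runs over families of non-overlapping closed intervals $I\subset J$ which meet $\cT_J$. Clearly $[x]_p\le\|x\|_p$. By Proposition \ref{prop:contact} (3) with $a=\alpha\gamma p$,
\begin{equation}\label{eq:small}
|x_{s,t}|\lesssim|t-s|^{\alpha\gamma}\ \text{ on }J\quad\Longrightarrow\quad[x]_p=o(1).
\end{equation}
Only the contact set of $Y$ enters this definition. This is why $\widetilde Y$ does not have to be adapted.
\smallskip

\emph{Step 1: the term $R$.} Let $\Xi_{s,t}=G_{s,t}(\delta_s)-G_{s,t}(0)$. The cutoffs in this expression equal $1$, and by uniform continuity of $V$ the Riemann sums of $\Xi$ converge to the increments of $R$. Moreover
\[
|\Xi_{s,t}-\Xi_{s,u}-\Xi_{u,t}|=|G_{u,t}(\delta_s)-G_{u,t}(\delta_u)|\le|\delta_{s,u}|\,\|G_{u,t}\|_{C^1}.
\]
By \eqref{eq:young}, $|R_{s,t}|\lesssim\|G\|_{p;[s,t]}(|\delta_{t_0}|+\|\delta\|_p)$. The $p$-variation of the continuous path $G$ on $J$ tends to $0$ with $|J|$. Therefore
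\begin{equation}\label{eq:R}
\|R\|_p\le o(1)\,(|\delta_{t_0}|+\|\delta\|_p).
\end{equation}

\emph{Step 2: the term $S$.} Let $x_u=V_u(\widetilde Z_u)-V_*$. Then $\|x\|_\infty+[x]_p=o(1)$, by \eqref{eq:flow}, \eqref{eq:holder} and \eqref{eq:small}. Let $\bar x_u$ be the value of $x$ at the last point of $\cT_J\cap[t_0,u]$, so that $\|\bar x\|_p\le[x]_p$. The Riemann sums of $\bar x_s\lambda_{s,t}$ converge to $\int\bar x\,d\lambda$, since $\bar x$ has countably many discontinuities and $\lambda$ is continuous. So \eqref{eq:young} gives $\|\int\bar x\,d\lambda\|_p\le o(1)\|\lambda\|_p$.

The difference $x-\bar x$ vanishes on $\cT_J$. On each component $I$ of $J\setminus\cT_J$ the path $L$ is constant, so $\lambda$ is monotone. By the Cauchy--Schwarz inequality and $p<2$,
\[
\int_J|x-\bar x|\,|d\lambda|\le\sum_I\osc(x;\bar I)\osc(\lambda;\bar I)\le[x]_p\|\lambda\|_p .
\]
Hence $\|S\|_p\le o(1)\|\lambda\|_p$. Together with \eqref{eq:delta} and \eqref{eq:R}, this yields
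\begin{equation}\label{eq:RS}
\|\delta\|_\infty+\|\delta\|_p\lesssim\Lambda,\qquad\|R+S\|_p\le o(1)\Lambda,\qquad\text{where }\Lambda=|\delta_{t_0}|+\|\lambda\|_p .
\end{equation}

\emph{Step 3: the constraint.} We have $h(\widetilde Y_t)-h(Y_t)=n_t\cdot\delta_t$, where
\[
n_t=\int_0^1\nabla(h\circ\Phi_t)(Z_t+\theta\delta_t)\,d\theta .
\]
Let $n_*=\nabla(h\circ\Phi_{t_*})(Z_{t_*})$. Then $n_*\cdot V_*=(\nabla h\cdot v)(Y_{t_*})=1$, and $\|n-n_*\|_\infty+[n]_p=o(1)$ by \eqref{eq:small}. By \eqref{eq:delta},
\begin{equation}\label{eq:e}
h(\widetilde Y)-h(Y)=\lambda+e,\qquad e=n_*\cdot(\delta_{t_0}+R+S)+(n-n_*)\cdot\delta .
\end{equation}
Here $|e_{t_0}|\lesssim|\delta_{t_0}|$, and $[e]_p\le o(1)\Lambda$ by \eqref{eq:RS}. We now show that
\begin{equation}\label{eq:sko}
\|\lambda\|_p\le|e_{t_0}|+[e]_p .
\end{equation}

To compute $\|\lambda\|_p$, it suffices to consider points $t_0=s_0<\dots<s_N$ along which the increments of $\lambda$ are nonzero and alternate in sign. Let $u_0=t_0$, and let $u_i$ be the first time in $(s_{i-1},s_i]$ at which $\lambda$ equals $\lambda_{s_i}$. If the $i$-th increment is positive, then $\widetilde L$ is not constant on any left neighborhood of $u_i$. Thus $h(\widetilde Y_{u_i})=0$, and $\lambda_{s_i}\le-e_{u_i}$ by \eqref{eq:e}. If it is negative, then in the same way $u_i\in\cT$ and $\lambda_{s_i}\ge-e_{u_i}$. Consequently
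\[
|\lambda_{s_0,s_1}|\le|e_{t_0}|+|e_{u_0,u_1}|,\qquad|\lambda_{s_{i-1},s_i}|\le|e_{u_{i-1},u_i}|\quad(i\ge2).
\]
Each interval $[u_{i-1},u_i]$ has an endpoint in $\cT_J$, which proves \eqref{eq:sko}.

It follows that $\Lambda\lesssim|\delta_{t_0}|+o(1)\Lambda$. Thus $\Lambda\lesssim|\delta_{t_0}|$ once $|J|$ and $|\delta_{t_0}|$ are small enough, and the claim follows from \eqref{eq:RS}.
\smallskip

\emph{Step 4: conclusion.} Cover $[0,1]$ by finitely many intervals given by the claim, and apply it from left to right. This gives $\sup|\delta|\lesssim|\delta_0|$ when $|\delta_0|$ is small enough. For larger $|\delta_0|$ the same bound follows from \eqref{eq:holder}. This proves (2) and the uniqueness of $Y$. The path $L$ is determined by $Y$ through \eqref{eq:def}, since $v\ne0$ on $\partial D$.

These properties define a co-analytic set of flows, so they hold almost surely on any probability space carrying $B$. The unique solution is a measurable function of the flow, since its graph is Borel. Every solution on $[0,t]$ extends to $[0,1]$, so uniqueness and measurability also hold on $[0,t]$. This gives adaptedness. Finally, the solutions in (3) form a precompact family by Lemma \ref{lem:apriori}. Each limit point satisfies \eqref{eq:constraint} and \eqref{eq:def}, and therefore equals $(Y,L)$. \qed

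\subsection{Proof of Theorem \ref{thm:neg}}

Write $B=(\beta,B^4)$, with $\beta=(B^1,B^2,B^3)$. For any $u$, the last coordinate of \eqref{eq:ce} gives $L_t=-\min_{s\le t}B^4_s$ and $\cT=\{t:B^4_t+L_t=0\}$. The first three coordinates solve
\begin{equation}\label{eq:X}
X_t=\beta_t+\int_0^tu(X_s)\,dL_s .
\end{equation}
Let $\nu_k=e_1$ for odd $k$ and $\nu_k=e_2$ for even $k$. For $x\in\R^3$ let $\pi_kx=(x\cdot\nu_{k+1},x_3)\in\R^2$, so that $\pi_k\nu_k=0$. The following lemma is proved in subsection \ref{sec:smalltime}.

\begin{lemma}\label{lem:smalltime}
Almost surely:
\begin{enumerate}
\item $L_t=t^{H+o(1)}$ as $t\to0$, and, for both projections, $|\pi_k\beta_t|=t^{H+o(1)}$ as $t\to0$ in $\cT$;
\item $Q(r):=\iint_{[0,1]^2}1_{\{|B^3_t-B^3_s|\le r\}}\,dL_s\,dL_t\lesssim r^{1-\eta}$ for every $\eta\in(0,1)$.
\end{enumerate}
\end{lemma}

\emph{Step 1: a random field.} We may assume $\gamma\ge\frac14$. Put
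\[
\kappa=\tfrac1{20}\big(\tfrac12-\gamma\big),\qquad\eps_k=\exp\big(-(1+\kappa)^k\big),\qquad R_k=\eps_k^\kappa,\qquad J_k=[R_{k+1}^{1/H},R_k^{1/H}].
\]
Let $R_{k,i}=R_k^{1+i\kappa/5}$, so that $R_{k,0}=R_k$ and $R_{k,5}=R_{k+1}$. Choose $\chi_k:\R^2\to[0,1]$ with Lipschitz constant at most $2/R_{k+1}$, equal to $1$ on $\{R_{k,4}\le|y|\le R_{k,1}\}$ and vanishing outside $\{\frac12R_{k,4}\le|y|\le2R_{k,1}\}$. Let $\psi(y)=(1-|y_1|)_+(1-|y_2|)_+$, whose integer translates sum to $1$, and set
\[
\psi_{k,j}(x)=\chi_k(\pi_kx)\,\psi(\eps_k^{-1}\pi_kx-j),\qquad j\in\mathbb Z^2 .
\]
Let $g=(g_0,(g_{k,j}))$ be a family of independent standard Gaussian variables, independent of $W$. Define
\[
u_k=\eps_k^{\gamma+\kappa}\sum_jg_{k,j}\psi_{k,j}\,\nu_k,\qquad u^n=\sum_{k=1}^nu_k,\qquad u=\sum_{k\ge1}u_k .
\]
Only $O(\eps_k^{-2})$ indices $j$ contribute to $u_k$. Almost surely, for large $k$, all of them satisfy $|g_{k,j}|\le\eps_k^{-\kappa/2}$. Then $\|u_k\|_\infty+\eps_k\|Du_k\|_\infty\lesssim\eps_k^{\gamma+\kappa/2}$, so the series for $u$ converges in the $\gamma$-H\"older norm. Since $u_k(x)=0$ for $|x|<\frac12R_{k+1}$, we also have $|u^n(x)|\lesssim|x|$, uniformly in $n$.

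Let $X^n$ and $\widetilde X^n$ solve \eqref{eq:X} with $u$ replaced by the Lipschitz field $u^n$, with respective initial values $0$ and $x_n=\eps_n^{1-10\kappa}g_0\nu_{n+1}$.
\smallskip

\emph{Step 2: the shears act one at a time.} In this step and the next, ``large $k$'' means $k_0\le k\le n$, where $k_0$ is a finite random variable which does not depend on $n$.

For large $n$ we have $|x_n|\le R_{n+1}^2$. If $X$ is either of the two solutions, Gronwall's lemma gives
\[
|X_t-\beta_t|\lesssim R_{n+1}^2+L_t\sup_{s\le t}|\beta_s|\le R_{n+1}^2+t^{2H-o(1)}.
\]
Before the interval $J_n$, we thus have $|X_t|<\frac12R_{n,4}$, and so $u^n(X_t)=0$. For large $k$ and $t\in J_k\cap\cT$, Lemma \ref{lem:smalltime} shows that both projections of $X_t$ have norm $t^{H+o(1)}$. This norm lies between $2R_{k+1,1}$ and $\frac12R_{k-1,4}$, so $u_l(X_t)=0$ for $l\ne k$. Hence $\pi_k(X-\beta)$ is constant on $J_k$.

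Define $\theta_k$ and $\widetilde\theta_k$, for all $k\le n$, by $\theta_n=0$, $\widetilde\theta_n=x_n$ and the common recursion
\begin{equation}\label{eq:rec}
\theta_{k-1}=\theta_k+\eps_k^{\gamma+\kappa}\sum_jg_{k,j}\,m_{k,j}(\theta_k)\,\nu_k,\qquad m_{k,j}(\theta)=\int_{J_k}\psi_{k,j}(\beta_t+\theta)\,dL_t .
\end{equation}
We have just shown that, for large $k$, these are the values of $X^n-\beta$ and $\widetilde X^n-\beta$ at the left endpoint of $J_k$.

For large $k$, the cutoff $\chi_k(\pi_kX^n_t)$ equals $1$ at all contact times with $R_{k,3}\le t^H\le R_{k,2}$. By Lemma \ref{lem:smalltime}, $\sum_jm_{k,j}(\theta_k)\ge R_{k+1}\ge\eps_k^{2\kappa}$. By Proposition \ref{prop:contact} (2), applied with $u=0$, the set $\cT$ is covered by $O(\tau^{-H-\eta})$ intervals of length $\tau=\eps_k^{1/\alpha}$. On each of them $\beta$ oscillates by $O(\eps_k)$. Taking $\alpha$ close to $H$ and $\eta$ small, we see that at most $\eps_k^{-1-\kappa}$ of the numbers $m_{k,j}(\theta_k)$ are nonzero. By the Cauchy--Schwarz inequality, for large $k$,
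\begin{equation}\label{eq:self}
\sum_jm_{k,j}(\theta_k)^2\ge\eps_k^{1+5\kappa}.
\end{equation}

\emph{Step 3: amplification.} Let $\cG_k$ be generated by $W$, $g_0$ and the $g_{l,j}$ with $l>k$. The variables $\theta_k$ and $\widetilde\theta_k$ are $\cG_k$-measurable. Given $\cG_k$, the $\nu_k$-coordinate of $\widetilde\theta_{k-1}-\theta_{k-1}$ is Gaussian, with variance
\[
\sigma_k^2=\eps_k^{2\gamma+2\kappa}\sum_j\big(m_{k,j}(\widetilde\theta_k)-m_{k,j}(\theta_k)\big)^2 .
\]
It is also Gaussian for $k=n+1$, with $\cG_{n+1}=\sigma(W)$ and $\sigma_{n+1}=\eps_n^{1-10\kappa}$.

Consider the overlap $\Gamma_k=\sum_jm_{k,j}(\theta_k)m_{k,j}(\widetilde\theta_k)$. It is at most the $dL\otimes dL$-measure of the set of $(s,t)$ for which both coordinates of $\pi_k(\beta_t-\beta_s+\widetilde\theta_k-\theta_k)$ have modulus at most $2\eps_k$. The second coordinate is $B^3_t-B^3_s$. Given $\cG_{k+1}$, the first is Gaussian with variance $\sigma_{k+1}^2$. Therefore
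\[
\E[\Gamma_k\,|\,\cG_{k+1}]\le\frac{2\eps_k}{\sigma_{k+1}}\,Q(2\eps_k),\qquad
\P\big(|\widetilde\theta_k-\theta_k|\le\eps_k\,\big|\,\cG_{k+1}\big)\le\frac{\eps_k}{\sigma_{k+1}} .
\]
It follows that the event
\[
E_k=\big\{\sigma_{k+1}\ge\eps_k^{1-10\kappa},\ Q(2\eps_k)\le\eps_k^{1-\kappa}\big\}\cap\big\{\Gamma_k>\eps_k^{1+6\kappa}\ \text{or}\ |\widetilde\theta_k-\theta_k|\le\eps_k\big\}
\]
has probability at most $3\eps_k^{3\kappa}$.

For large $k$, the bound on $Q$ in this event holds by Lemma \ref{lem:smalltime}. Suppose that $k$ is large, that $\sigma_{k+1}\ge\eps_k^{1-10\kappa}$, and that $E_k$ does not occur. Then $|\widetilde\theta_k-\theta_k|>\eps_k$, and by \eqref{eq:self},
\[
\sigma_k\ge\eps_k^{\gamma+\kappa}\big(\eps_k^{1+5\kappa}-2\eps_k^{1+6\kappa}\big)^{1/2}\ge\eps_k^{\gamma+\frac12+4\kappa}=\eps_k^{1-16\kappa}\ge\eps_{k-1}^{1-10\kappa}.
\]
This is where $\gamma<\frac12$ is used. Downward induction from $k=n$ now gives, for all $l\le n$,
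\begin{equation}\label{eq:sep}
\P\big(\|\widetilde X^n-X^n\|_\infty\le\eps_l\big)\le p_l:=\P(k_0>l)+3\sum_{k\ge l}\eps_k^{3\kappa}.
\end{equation}
The numbers $p_l$ do not depend on $n$, and tend to $0$.
\smallskip

\emph{Step 4: fixing the field.} Choose $l_i$ with $p_{l_i}\le4^{-i}$. Let $q_{n,i}(g)$ be the conditional probability given $g$ of the event in \eqref{eq:sep} with $l=l_i$, and put $q_{n,i}=0$ if $l_i>n$. Then $\E\sum_{i\ge1}2^iq_{n,i}\le1$. By Fatou's lemma we can fix a value of $g$ for which the bounds of Step 1 hold and, along a subsequence of $n$, $q_{n,i}(g)\le C2^{-i}$ for all $i$.

The field $u$ is now deterministic, and $X^n$ and $\widetilde X^n$ are adapted to $B$. The increments of $X^n-\beta$ and $\widetilde X^n-\beta$ are bounded by a constant times those of $L$, so the laws of $(W,B,X^n,\widetilde X^n)$ are tight. Let $(W,B,X,\widetilde X)$ be a limit along the subsequence. Since $u^n\to u$ uniformly and $x_n\to0$, both $X$ and $\widetilde X$ solve \eqref{eq:X}. As in subsection \ref{sec:adapted}, they give adapted solutions for a common filtration. Finally $\P(\|\widetilde X-X\|_\infty<\eps_{l_i})\le C2^{-i}$ for every $i$, so that $X\ne\widetilde X$ almost surely. \qed

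\section{Gaussian computations}\label{sec:gauss}

\subsection{Proof of Proposition \ref{prop:contact}}

The idea is that coming within $r$ of the boundary is not much more likely than receiving a push of size $r$, and that there can be only $L_1/r$ such pushes.

Choose $\alpha<H$ with $\alpha(1+\gamma)>H$, and $\eta\in(0,1)$. Let $\tau$ be a negative power of $2$, and $r=\tau^H$. For $u\in[0,\tau)$, consider the times $t_k=u+kτ$ which lie in $[0,1]$. For $k\ge1$ set
\[
N_k=h(Y_{t_{k-1}})+\nabla h(Y_{t_{k-1}})\cdot\xi_{t_{k-1},t_k}(Y_{t_{k-1}}),\qquad
A_k^\pm=\{h(Y_{t_{k-1}})\le c_0,\ N_k\le\pm2r\}.
\]
Almost surely, for small $\tau$ the remainder in \eqref{eq:exph} is at most $r$. Then, for all $u$ and $k$,
\begin{equation}\label{eq:impl}
h(Y_{t_k})\le r\ \Longrightarrow\ A_k^+,\qquad\qquad A_k^-\ \Longrightarrow\ L_{t_{k-1},t_k}\ge r .
\end{equation}
In particular, for small $\tau$, fewer than $M=\tau^{-H-\eta}$ of the events $A^-_k$ occur.

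On $\{|h|\le c_0\}$ the vector $f^\top\nabla h$ is bounded away from $0$. So by \eqref{eq:lnd}, when $h(Y_{t_{k-1}})\le c_0$, the variable $N_k$ is Gaussian given $\cF_{t_{k-1}}$, with standard deviation at least $cr$. By a shift of the Gaussian density and H\"older's inequality, the standard normal distribution function satisfies $\Psi(x+y)\le C\Psi(x)^{1-\eta}$ for $x\in\R$ and $0\le y\le4/c$. Since $q^{1-\eta}\le\tau^{-\eta}(q+\tau)$ for $q\ge0$, we obtain
\[
\P(A_k^+\,|\,\cF_{t_{k-1}})\le C\tau^{-\eta}\big(\P(A_k^-\,|\,\cF_{t_{k-1}})+\tau\big),
\]
with deterministic $C$.

Let $S(u)$ be the number of $k$ such that $A_k^+$ occurs and fewer than $M$ of $A^-_1,\dots,A^-_{k-1}$ occur. The last condition is $\cF_{t_{k-1}}$-measurable, so $\E S(u)\le C\tau^{-\eta}(M+2)$. By Markov's inequality and the Borel--Cantelli lemma, $\int_0^\tau S(u)du\le\tau^{1-H-3\eta}$ for all small dyadic $\tau$. By \eqref{eq:impl},
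\[
\Leb\{t:h(Y_t)\le\tau^H\}\le\tau+\int_0^\tau S(u)\,du\le2\tau^{1-H-3\eta}.
\]
Since $\eta$ is arbitrary, this proves (1).

On an interval of length at most $2\tau$ which meets $\cT$, we have $h(Y)\lesssim\tau^\alpha$. By (1), a family as in (2) has $O(\tau^{-1+\alpha(1/H-1-\eta)})$ members. Taking $\alpha$ close to $H$ and $\eta$ small gives (2). Summing (2) over dyadic lengths, with $\eta=(a-H)/2$, gives (3). \qed

\subsection{Proof of Proposition \ref{prop:avg}}\label{sec:avg}

Let $\pi$ be the orthogonal projection onto $\nabla h(y_*)^\perp$, which we identify with $\R^{d-1}$. For $y$ near $y_*$, let $P(y)$ be the orthogonal projection of $\R^m$ onto $(f^\top\nabla h(y))^\perp$. Since $f(y_*)$ is onto, $f(y_*)P(y_*)$ has range $\nabla h(y_*)^\perp$. By continuity, there are a ball $O$ centered at $y_*$ and $c>0$ such that
\begin{equation}\label{eq:nondeg}
\big(\pi f(y')P(y)\big)\big(\pi f(y')P(y)\big)^\top\ge c\,\mathrm{Id}\qquad\text{for all }y,y'\in O .
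\end{equation}
Shrinking $O$, we may assume that $\pi$ is bi-Lipschitz on $\partial D\cap O$. Then $v=w\circ\pi$ on $\partial D\cap O$, for some bounded $\gamma$-H\"older map $w$ on $\R^{d-1}$. We take $\bar v=w\circ\pi$, and any cutoff $\chi$ supported in $O$ and equal to $1$ near $y_*$.

The main estimate concerns a single band of frequencies.

\begin{lemma}\label{lem:band}
Let $(a_t(z))_{z\in\mathbb B}$ be an adapted scalar field which vanishes unless $Y_t,Y^z_t\in O$. Assume that it is almost surely bounded, uniformly Lipschitz in $z$, and uniformly $\alpha$-H\"older in $t$ for every $\alpha<H$. For $n\ge1$, let $F_n:\R^{d-1}\to[-1,1]$ be a deterministic function with Fourier support in $\{2^{n-1}\le|\cdot|\le2^{n+1}\}$, and put
\[
A^n_t(z)=\int_0^ta_u(z)F_n(\pi Y^z_u)\,dL_u .
\]
Then almost surely, for every $\eta>0$, the $p$-variation of $A^n$ in $C(\mathbb B)$ is $O(2^{-n(1-1/p-\eta)})$.
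\end{lemma}

\begin{proof}
Write $\eps=2^{-n}$, $F=F_n$ and $A=A^n$, and fix a small $\eta>0$. We write $x\preceq y$ if $x\lesssim\eps^{-c\eta}y$ for large $n$, with $c$ depending only on $H$. It suffices to prove that $\|A\|_p^p\preceq\eps^{p-1}$. Set
\[
\alpha=H(1-\eta),\qquad\tau^{-1}=\lceil\eps^{-(1-\eta)/H}\rceil,\qquad r=\eps^{1-2\eta},\qquad\varrho=r^{1+\gamma}.
\]
Then $\tau^\alpha=o(r)$. So for large $n$, on every interval of length $2\tau$, the paths $L$, $h(Y)$ and $a(z)$ oscillate by at most $r$, and the remainders in \eqref{eq:expY} and \eqref{eq:exph} are at most $\varrho$.

Let $t_k=k\tau$ and $I_k=[t_k,t_{k+1}]$. We call $k\ge1$ \emph{active} if $h(Y_{t_{k-1}})\le r$. The other blocks $I_k$ with $k\ge1$ do not meet $\cT$. On an active block $h(Y)\le2r$. By Proposition \ref{prop:contact} (1), the number $N$ of active blocks therefore satisfies
\begin{equation}\label{eq:N}
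N\preceq\eps^{-1}.
\end{equation}

\emph{Step 1: a flat model.} Let $k$ be active and $s=t_{k-1}$. For $u\in[s,t_{k+1}]$ define
\[
\ell_u=\max_{s\le u'\le u}\big(h(Y_s)+\nabla h(Y_s)\cdot\xi_{s,u'}(Y_s)\big)^-,\qquad
\widehat Y^z_u=Y^z_s+\xi_{s,u}(Y^z_s)+v^z_s\ell_u .
\]
Skorokhod's formula for reflection on a half-line, applied to \eqref{eq:exph}, gives the first of the bounds
\begin{equation}\label{eq:flat}
|L_{s,u}-\ell_u|\le\varrho,\qquad|Y^z_u-\widehat Y^z_u|\lesssim\varrho,
\end{equation}
and the second then follows from \eqref{eq:expY}. Set
\[
\zeta_k(z)=1_{\{|a_s(z)|\le\eps^{-\eta},\ \ell_{t_{k+1}}\le2r\}}\;a_s(z)\int_{I_k}F(\pi\widehat Y^z_u)\,d\ell_u .
\]
Then $|\zeta_k(z)|\le2r\eps^{-\eta}$ surely. Almost surely, for large $n$, all the indicators equal $1$. We claim that
\begin{equation}\label{eq:err}
\sum_{k\text{ active}}\mathcal E_k\preceq\eps^\gamma,\qquad\text{where }\mathcal E_k=\sup_z|A_{t_k,t_{k+1}}(z)-\zeta_k(z)|.
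\end{equation}

Bernstein's inequality gives $\|DF\|_\infty\lesssim\eps^{-1}$. Put $x_u=F(\pi Y^z_u)$ and $\mu_u=L_{s,u}-\ell_u$. Replacing successively $a_u$ by $a_s$, $dL$ by $d\ell$, and $Y^z$ by $\widehat Y^z$, we get
\[
|A_{t_k,t_{k+1}}(z)-\zeta_k(z)|\lesssim r^2+\Big|\int_{I_k}x\,d\mu\Big|+\eps^{-1}\varrho r .
\]
Cut $I_k$ at the first times at which $L_{t_k,\cdot}$ reaches $\varrho,2\varrho,\dots$; these are contact times. By \eqref{eq:flat}, $|\mu|\le\varrho$, and $\mu$ has total variation at most $4\varrho$ on each resulting piece $I$. Freezing $x$ at the left endpoint of each piece and summing by parts, we find
\[
\Big|\int_{I_k}x\,d\mu\Big|\le2\varrho+5\varrho\sum_{I\subset I_k}\osc(x;I)\lesssim\varrho+\eps^{-1}\varrho\sum_{I\subset I_k}|I|^\alpha .
\]

We now sum $|I|^\alpha$ over the pieces of all active blocks. The blocks which were not cut contribute at most $N\tau^\alpha\preceq1$. All other pieces meet $\cT$, and there are at most $N+L_1/\varrho\lesssim\eps^{-2}$ of them. By H\"older's inequality and Proposition \ref{prop:contact} (3) with exponent $H(1+\eta)$, they contribute $O(\eps^{-4\eta})$. Hence
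\[
\sum_{k\text{ active}}\mathcal E_k\preceq N(r^2+\varrho+\eps^{-1}\varrho r)+\eps^{-1}\varrho\preceq\eps^\gamma,
\]
which is \eqref{eq:err}.
\smallskip

\emph{Step 2: cancellation.} Fix $z$ and $k$, and work on the $\cF_s$-measurable event that $k$ is active and $Y_s,Y^z_s\in O$. Split the process $\widetilde B^s$ of \eqref{eq:lnd} into $P(Y_s)\widetilde B^s$ and $(\mathrm{Id}-P(Y_s))\widetilde B^s$. These two processes are independent given $\cF_s$. Let $\cG$ be generated by $\cF_s$ and the second of them.

The whole path $\ell$ is $\cG$-measurable, and so are all the factors of $\zeta_k(z)$ other than the integral. Given $\cG$, the vector $\pi\widehat Y^z_u$ is Gaussian. For $u\in I_k$ we have $u-s\ge\tau$, so by \eqref{eq:nondeg} its covariance is at least $c\,\eps^{2-2\eta}\,\mathrm{Id}$. The assumption on the Fourier support of $F$ implies $\|e^{t\Delta}F\|_\infty\le Ce^{-ct/\eps^2}$, see \cite[Lemma 2.4]{BCD}. Conditioning first on $\cG$, we obtain
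\begin{equation}\label{eq:mean}
\big|\E[\zeta_k(z)\,|\,\cF_{t_{k-1}}]\big|\le C\exp(-c\,\eps^{-2\eta}),
\end{equation}
with deterministic constants. If $Y_s$ or $Y^z_s$ is outside $O$, then $\zeta_k(z)=0$.

Let $k_1<k_2<\cdots$ be the active even indices. The times $t_{k_i-1}$ are stopping times, $\zeta_k(z)$ is $\cF_{t_{k+1}}$-measurable, and $k_i+1\le k_{i+1}-1$. So the variables $\zeta_{k_i}(z)$, centered by the means in \eqref{eq:mean} and continued by zero when the list ends, are martingale differences bounded by $4r\eps^{-\eta}$. By Azuma's inequality, the sum of $j$ given consecutive terms exceeds $4r\eps^{-2\eta}\sqrt j$ in modulus with probability at most $2\exp(-\eps^{-2\eta}/2)$. The same holds for odd indices.

Take a union bound over the polynomially many such sums, and over $z$ in an $\eps^3$-net of $\mathbb B$. By the Borel--Cantelli lemma, almost surely, for all $z$ in the net and all $s<t$,
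\begin{equation}\label{eq:azuma}
\Big|\sum_{k\text{ active},\ I_k\subset[s,t]}\zeta_k(z)\Big|\preceq\eps\sqrt{N(s,t)},
\end{equation}
where $N(s,t)$ is the number of terms in the sum.
\smallskip

\emph{Step 3: the $p$-variation.} The block $I_0$ and the two incomplete blocks at the ends of $[s,t]$ contribute $O(\min(L_{s,t},r))$ to $A_{s,t}$. Moving $z$ to a point of the net changes $A_{s,t}$ by $O(\eps^2L_{s,t})$. Thus \eqref{eq:azuma} gives
\[
\sup_z|A_{s,t}(z)|\preceq\eps\sqrt{N(s,t)}+\sum_{k\text{ active},\ I_k\subset[s,t]}\mathcal E_k+\min(L_{s,t},r)+\eps^2L_{s,t}.
\]
Raise this to the power $p$ and sum over a partition of $[0,1]$. We have $N(s,t)^{p/2}\le N(s,t)$, so \eqref{eq:N} and \eqref{eq:err} yield
\[
\|A\|_p^p\preceq\eps^pN+\eps^{\gamma p}+r^{p-1}+\eps^{2p}\preceq\eps^{p-1},
\]
where the last step uses $\gamma p>1>p-1$.
\end{proof}

We can now prove the proposition. Take a Littlewood--Paley decomposition $w=\sum_{n\ge0}w_n$. The $w_n$ are smooth, those with $n\ge1$ have Fourier support as in Lemma \ref{lem:band}, and
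\[
\|w_n\|_\infty+2^{-n}\|Dw_n\|_\infty\lesssim2^{-n\gamma}.
\]
Let $G^n$ be defined like $G$, with $w_n$ in place of $w$. It is a continuous path of bounded variation in $C^1(\mathbb B;\R^d)$. The path $G^n$ has total variation $O(2^{-n\gamma})$ in $C(\mathbb B)$, and so do the terms of $D_zG^n$ in which the derivative does not fall on $w_n$. The remaining term is
\[
\int_0^t\chi(Y_u)\chi(Y^z_u)\,D\Phi_u(Z_u+z)^{-1}\,Dw_n(\pi Y^z_u)\,\pi D\Phi_u(Z_u+z)\,dL_u .
\]
Each of its entries is $C2^{n(1-\gamma)}$ times a finite sum of integrals covered by Lemma \ref{lem:band}, the hypotheses on $a$ following from \eqref{eq:flow} and \eqref{eq:holder}. Hence the $p$-variation of $G^n$ in $C^1(\mathbb B;\R^d)$ is $O(2^{-n(\gamma-1/p-\eta)})$. For $\eta<\gamma-\frac1p$ this is summable, and $G=\sum_nG^n$ has the stated regularity. \qed

\subsection{Proof of Lemma \ref{lem:smalltime}}\label{sec:smalltime}

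We use Molchan's theorem \cite{Mol99}, which by scaling states that
\begin{equation}\label{eq:molchan}
\P(L_1\le\rho)=\rho^{1/H-1+o(1)}\qquad\text{as }\rho\to0 .
\end{equation}
The upper bounds in (1) follow from the H\"older continuity of $B$. By \eqref{eq:molchan} and scaling, the probabilities $\P(L_{2^{-i}}\le2^{-i(H+\eta)})$ are summable for every $\eta>0$. Since $L$ is monotone, this gives the lower bound on $L$.

Let $\pi$ be one of the two projections. We claim that for small $\rho$,
\begin{equation}\label{eq:polar}
\P\big(\exists\,t\in\cT\cap[\tfrac12,1]:\ |\pi\beta_t|\le\rho\big)\le C\rho^{1/2}.
\end{equation}
Take a grid of mesh $\rho^{1/H+1/4}$ in $[\frac12,1]$. The H\"older norms of $B$ of order less than $H$ have Gaussian tails. So, outside an event of probability $O(\rho)$, the path $B$ oscillates by at most $\rho/2$ between grid points. The event in \eqref{eq:polar} then forces $B^4_t+L_t\le\rho$ and $|\pi\beta_t|\le2\rho$ at some grid point $t$. By time reversal, $B^4_t+L_t$ has the law of $L_t$, and it is independent of the two-dimensional Gaussian vector $\pi\beta_t$. By \eqref{eq:molchan}, each grid point contributes at most $C\rho^{1/H-5/4}\rho^2$. Summing gives \eqref{eq:polar}. Now rescale \eqref{eq:polar} to $[2^{-i-1},2^{-i}]$, with $\rho=2^{-i\eta}$, and apply the Borel--Cantelli lemma. This completes the proof of (1).

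For (2), let $\theta\in(0,1)$. Since $B^3$ is independent of $L$,
\[
\E[Q(r)\,|\,L]\le\iint\min\big(1,r|t-s|^{-H}\big)\,dL_s\,dL_t\le r^\theta\iint|t-s|^{-H\theta}\,dL_s\,dL_t .
\]
The last integral is finite, because $L$ is $\alpha$-H\"older for some $\alpha>H\theta$. We conclude by the Borel--Cantelli lemma, applied conditionally on $L$ along dyadic values of $r$. \qed

\begin{thebibliography}{99}

\bibitem{Aida15}
S.~Aida.
\newblock Reflected rough differential equations.
\newblock {\em Stochastic Process. Appl.}, 125(9):3570--3595, 2015.

\bibitem{Aida16}
S.~Aida.
\newblock Rough differential equations containing path-dependent bounded variation terms.
\newblock arXiv:1608.03083, 2016.

\bibitem{ALP21}
A.~L. Allan, C.~Liu, and D.~J. Pr\"omel.
\newblock C\`adl\`ag rough differential equations with reflecting barriers.
\newblock {\em Stochastic Process. Appl.}, 142:79--104, 2021.

\bibitem{BCD}
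H.~Bahouri, J.-Y. Chemin, and R.~Danchin.
\newblock {\em Fourier analysis and nonlinear partial differential equations}.
\newblock Springer, Heidelberg, 2011.

\bibitem{BB06}
R.~F. Bass and K.~Burdzy.
\newblock Pathwise uniqueness for reflecting Brownian motion in certain planar Lipschitz domains.
\newblock {\em Electron. Commun. Probab.}, 11:178--181, 2006.

\bibitem{BB08}
R.~F. Bass and K.~Burdzy.
\newblock On pathwise uniqueness for reflecting Brownian motion in $C^{1+\gamma}$ domains.
\newblock {\em Ann. Probab.}, 36(6):2311--2331, 2008.

\bibitem{BCSW18}
L.~Benigni, C.~Cosco, A.~Shapira, and K.~J. Wiese.
\newblock Hausdorff dimension of the record set of a fractional Brownian motion.
\newblock {\em Electron. Commun. Probab.}, 23, 2018.

\bibitem{CMR17}
C.~Castaing, N.~Marie, and P.~Raynaud de Fitte.
\newblock Sweeping processes perturbed by rough signals.
\newblock arXiv:1702.06495, 2017.

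\bibitem{CG16}
R.~Catellier and M.~Gubinelli.
\newblock Averaging along irregular curves and regularisation of ODEs.
\newblock {\em Stochastic Process. Appl.}, 126(8):2323--2366, 2016.

\bibitem{CQ02}
L.~Coutin and Z.~Qian.
\newblock Stochastic analysis, rough path analysis and fractional Brownian motions.
\newblock {\em Probab. Theory Related Fields}, 122(1):108--140, 2002.

\bibitem{Dav07}
A.~M. Davie.
\newblock Uniqueness of solutions of stochastic differential equations.
\newblock {\em Int. Math. Res. Not.}, Art. ID rnm124, 2007.

\bibitem{DGHT19}
A.~Deya, M.~Gubinelli, M.~Hofmanov\'a, and S.~Tindel.
\newblock One-dimensional reflected rough differential equations.
\newblock {\em Stochastic Process. Appl.}, 129(9):3261--3281, 2019.

\bibitem{FS15}
A.~Falkowski and L.~S\l{}omi\'nski.
\newblock Stochastic differential equations with constraints driven by processes with bounded $p$-variation.
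\newblock {\em Probab. Math. Statist.}, 35(2):343--365, 2015.

\bibitem{FV}
P.~K. Friz and N.~B. Victoir.
\newblock {\em Multidimensional stochastic processes as rough paths}.
\newblock Cambridge University Press, Cambridge, 2010.

\bibitem{Gas21}
P.~Gassiat.
\newblock Non-uniqueness for reflected rough differential equations.
\newblock {\em Ann. Inst. Henri Poincar\'e Probab. Stat.}, 57(3):1369--1387, 2021. arXiv:2001.11914.

\bibitem{GM23}
P.~Gassiat and \L.~M\c{a}dry.
\newblock Perturbations of singular fractional SDEs.
\newblock {\em Stochastic Process. Appl.}, 161:137--172, 2023.

\bibitem{Ger23}
M.~Gerencs\'er.
\newblock Regularisation by regular noise.
\newblock {\em Stoch. Partial Differ. Equ. Anal. Comput.}, 11:714--729, 2023.

\bibitem{HR26}
E.~Hess-Childs and K.~Rowan.
\newblock Sharp pathwise nonuniqueness for additive SDEs.
\newblock arXiv:2604.23883, 2026.

\bibitem{Le20}
K.~L\^e.
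\newblock A stochastic sewing lemma and applications.
\newblock {\em Electron. J. Probab.}, 25, Paper No. 38, 2020.

\bibitem{LS84}
P.-L. Lions and A.-S. Sznitman.
\newblock Stochastic differential equations with reflecting boundary conditions.
\newblock {\em Comm. Pure Appl. Math.}, 37(4):511--537, 1984.

\bibitem{Mol99}
G.~M. Molchan.
\newblock Maximum of a fractional Brownian motion: probabilities of small values.
\newblock {\em Comm. Math. Phys.}, 205(1):97--111, 1999.

\bibitem{Pie94}
R.~T. Pierrehumbert.
\newblock Tracer microstructure in the large-eddy dominated regime.
\newblock {\em Chaos Solitons Fractals}, 4(6):1091--1110, 1994.

\bibitem{Sai87}
Y.~Saisho.
\newblock Stochastic differential equations for multidimensional domain with reflecting boundary.
\newblock {\em Probab. Theory Related Fields}, 74(3):455--477, 1987.

\bibitem{Tan79}
H.~Tanaka.
\newblock Stochastic differential equations with reflecting boundary condition in convex regions.
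\newblock {\em Hiroshima Math. J.}, 9(1):163--177, 1979.

\bibitem{Tsi75}
B.~S. Tsirelson.
\newblock An example of a stochastic differential equation having no strong solution.
\newblock {\em Theory Probab. Appl.}, 20(2):416--418, 1975.

\end{thebibliography}
\end{document}
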